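\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\Orb}{\operatorname{Orb}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\tT}{\widetilde{\mathbb T}}
\newcommand{\cF}{\mathcal F}
\newcommand{\hd}{\hat d}
\newcommand{\mm}{\mathfrak m}
\newcommand{\vep}{\varepsilon}

\title[Equilibrium states for sectional-hyperbolic attractors]{Equilibrium states for sectional-hyperbolic attractors without a pressure gap or genericity}
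\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pacifico, F.~Yang and J.~Yang conjectured that, under a $C^1$ open and dense condition, a H\"older potential on a sectional-hyperbolic attractor has at most one non-atomic ergodic equilibrium state. We prove this conjecture for $C^1$ vector fields, and we describe what happens without the condition. Every sectional-hyperbolic attractor is a homoclinic class and contains a canonical nowhere dense compact invariant set outside which each H\"older potential has at most one ergodic equilibrium state. The measure of maximal entropy is unique for every singular-hyperbolic attractor in dimension three. In every higher dimension, there are sectional-hyperbolic attractors with any prescribed finite number of ergodic measures of maximal entropy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

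The Lorenz attractor is the basic example of a chaotic flow in which regular orbits accumulate on a zero of the vector field. Its geometry is described by singular hyperbolicity \cite{MPP,Tu}, whose higher-dimensional version is sectional hyperbolicity \cite{MM}. It is natural to ask how much of Bowen's theory \cite{Bo} survives for such attractors. Recall that an \emph{equilibrium state} of a continuous function $\phi$ on a compact invariant set $\Lambda$ is an invariant probability measure attaining
\[
P(\phi)=\sup\Big\{h_\mu+\int\phi\,d\mu:\ \supp\mu\subset\Lambda\Big\},
\]
where $h_\mu$ is the entropy of the time-one map. For $\phi\equiv0$ these are the measures of maximal entropy.

Building on the criterion of Climenhaga and Thompson \cite{CT}, Pacifico, F.~Yang and J.~Yang \cite{PYY} proved that a H\"older function $\phi$ has a unique equilibrium state on a sectional-hyperbolic attractor $\Lambda$ of a $C^1$ vector field, under three assumptions:
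\begin{enumerate}
\item[(A)] the singularities in $\Lambda$ are hyperbolic;
\item[(B)] some periodic orbit $\gamma\subset\Lambda$ has a stable manifold that is dense in $\Lambda$, and an unstable manifold that meets the strong stable leaf of every regular point of $\Lambda$;
\item[(C)] $\phi(\sigma)<P(\phi)$ for every singularity $\sigma\in\Lambda$.
\end{enumerate}
Assumptions (A) and (B) hold for the classical Lorenz attractor and, by Crovisier and D.~Yang \cite{CY}, for an open and dense set of $C^1$ vector fields. It is conjectured in \cite[Section 1.1]{PYY} that, under (A) and (B) alone, at most one ergodic equilibrium state is non-atomic.

There has been progress in two directions. In the $C^1$ category, the theorem of \cite{PYY} was extended to star flows in \cite{PYYstar}, still with the pressure gap (C) and a condition of generic type. For $C^{1+\beta}$ vector fields, Li and Liu \cite{LL} and, independently, Buzzi, Crovisier, Lima, Luo and D.~Yang \cite{BCLLY} constructed symbolic models for singular flows. These give at most one equilibrium state in each homoclinic class of regular hyperbolic measures, and hence the conjecture for $C^{1+\beta}$ vector fields. This approach requires H\"older continuous derivatives, and it does not say which measures are homoclinically related. We also mention a preprint of Leplaideur \cite{Le}, which states uniqueness among regular measures for $C^2$ attractors in dimension three. We use none of these results.

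Our first theorem settles the conjecture in its original regularity, and does not need (A).

\begin{main}\label{m.A}
Let $\Lambda$ be a sectional-hyperbolic attractor of a $C^1$ vector field $X$ satisfying \emph{(B)}. Then every H\"older function has at most one non-atomic ergodic equilibrium state on $\Lambda$, and such a state has support $\Lambda$. In particular there are at most $\#(\Sing(X)\cap\Lambda)+1$ ergodic equilibrium states.
\end{main}

It is a special case of a theorem that holds for all attractors.

\subsection{Statement of the main results}
Let $X$ be a $C^1$ vector field on a closed Riemannian manifold $M$, with flow $f_t$. We write $x_t=f_t(x)$, $\Sing(X)=\{X=0\}$ and $\Reg(X)=M\setminus\Sing(X)$.

\begin{definition}
A compact invariant set $\Lambda$ is an \emph{attractor} if $\Lambda=\bigcap_{t\ge0}f_t(U)$ for a forward invariant neighborhood $U$, and $\omega(x)=\Lambda$ for some $x\in\Lambda$. It is \emph{sectional-hyperbolic} if it has a dominated splitting $T_\Lambda M=E\oplus F$ with $\dim F\geq2$, such that $Df_t$ contracts $E$ and expands the area of every $2$-plane in $F$, at uniform exponential rates.
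\end{definition}

The basin of $\Lambda$ carries the strong stable foliation $\cF^s$. Put $W^s(\Orb(x))=\bigcup_t\cF^s(x_t)$ and define the \emph{exceptional set}
\[
K=\big\{x\in\Lambda:\ \text{the closure of }W^s(\Orb(x))\text{ does not contain }\Lambda\big\}.
\]

\begin{main}\label{m.B}
Let $\Lambda$ be any sectional-hyperbolic attractor of a $C^1$ vector field.
\begin{enumerate}
\item $\Lambda$ is a homoclinic class. The set $K$ is compact, invariant and nowhere dense in $\Lambda$, and it contains $\Sing(X)\cap\Lambda$. Equality $K=\Sing(X)\cap\Lambda$ holds if and only if \emph{(B)} holds.
\item Every H\"older function has at most one ergodic equilibrium state that is not supported in $K$. Such a state has support $\Lambda$.
\end{enumerate}
\end{main}

That $\Lambda$ is a homoclinic class was known in dimension three \cite{AP} and for an open and dense set of vector fields \cite{CY}. The next two theorems describe what can happen on $K$.

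\begin{main}\label{m.C}
Let $\Lambda$ be a sectional-hyperbolic attractor of a $C^1$ vector field satisfying \emph{(A)}, and let $\phi$ be H\"older.
\begin{enumerate}
\item If \emph{(C)} holds, then $\phi$ has finitely many ergodic equilibrium states.
\item If $\dim F=2$, in particular if $\dim M=3$, then $K$ carries finitely many ergodic measures, each supported on a singularity or a periodic orbit. Hence $\phi$ has finitely many ergodic equilibrium states, at most one of which has positive entropy, and $\Lambda$ has a unique measure of maximal entropy.
\end{enumerate}
\end{main}

\begin{main}\label{m.D}
For all $n\ge4$ and $k\ge1$ there is a $C^\infty$ vector field on a closed $n$-manifold with a sectional-hyperbolic attractor that satisfies \emph{(A)}, has $\dim F=3$, and has exactly $k$ ergodic measures of maximal entropy. Each of them is supported on a horseshoe.
\end{main}

Thus the statement ``every sectional-hyperbolic attractor with hyperbolic singularities has a unique measure of maximal entropy'' is true in dimension three and false in every higher dimension. In particular, (B) cannot be deleted from the theorem of \cite{PYY} or from Theorem~\ref{m.A}, and the finiteness in Theorem~\ref{m.C}(1) cannot be improved to a universal bound. We do not know whether finiteness persists when $\dim F\geq 3$ and both (B) and (C) fail.

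\subsection{Structure of the paper and sketch of the proofs}
Section~\ref{s.pre} collects background. In Section~\ref{s.good} we measure distances relative to the flow speed, following Liao. In this metric the Bowen property and shadowing hold for every orbit segment whose speed does not decay too fast when read backwards from its endpoint. Section~\ref{s.main} reduces Theorems~\ref{m.A}--\ref{m.C} to three statements, which are proved in Sections~\ref{s.count}--\ref{s.two}.

Without (C), the remaining orbit segments may carry full pressure, so we do not estimate them at all. Instead, normalize $P(\phi)=0$ and let $Z_n$ be the partition sum over segments of length $n$ that begin and end in a small set of positive measure for an equilibrium state. A typical orbit can be cut at its visits to this set in many ways, which gives $\sum_nZ_ne^{-sn}\gtrsim1/s$. If there were a second equilibrium state, with sums $Z_n'$, gluing would give $\sum_{a+b=n}Z_aZ_b'\lesssim1$. The product of the two series would then be both $\gtrsim 1/s^2$ and $\lesssim 1/s$. The idea of gluing typical segments of two measures at a variable time, and of recovering that time from Birkhoff averages, is due to Pavlov \cite{Pa}. The lower bound by cutting is what allows us to use it without a global specification property.

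Section~\ref{s.escape} shows that orbits can be steered away from the singularities. This is a version of the growth of center-unstable disks to a uniform size, for which see \cite{CY,Ar}. Section~\ref{s.two} adapts an argument of Li and Yorke \cite{LY} for interval maps. The examples in Section~\ref{s.ex} use the surgery of Bonatti, Pumari\~no and Viana \cite{BPV}, arranged so that some horseshoes can be approached only by first passing near a singularity.

\section{Preliminaries}\label{s.pre}

Until Section~\ref{s.ex}, $\Lambda$ is a sectional-hyperbolic attractor of a $C^1$ vector field and $\phi$ is H\"older. We write $(x,t)$ for the orbit segment $\{x_s:0\le s\le t\}$, $\Phi(x,t)=\int_0^t\phi(x_s)\,ds$, and $\|X\|=\max|X|$. The conorm of a linear map is denoted by $\mm(\cdot)$. An invariant measure is \emph{regular} if it gives zero mass to $\Sing(X)$. An ergodic measure is regular if and only if it is non-atomic.

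\subsection{Sectional-hyperbolic attractors}
A vector that stays bounded under backward iteration lies in $F$. Hence $X\in F$ on $\Lambda$. Every periodic orbit $\gamma\subset\Lambda$ is hyperbolic, $W^s(\gamma)$ is the union of the leaves $\cF^s(x)$ with $x\in\gamma$, and $W^u(\gamma)$ lies in $\Lambda$ and is tangent to $F$. The local leaves of $\cF^s$ are uniformly contracted $C^1$ disks, tangent to $E$ on $\Lambda$, which vary continuously in the $C^1$ topology over a neighborhood of $\Lambda$ \cite{AM}. In particular, every intersection of $W^u(\gamma)$ with a leaf of $\cF^s$ is transverse. Let $H(\gamma)$ be the homoclinic class of $\gamma$, and let
\[
O_\gamma=\bigcup_{y\in W^u(\gamma)}\cF^s(y).
\]

\begin{lemma}\label{l.O}
Let $\gamma\subset\Lambda$ be a periodic orbit.
\begin{enumerate}
\item $O_\gamma$ is open, invariant, $\cF^s$-saturated and contains no singularity. The set $W^u(\gamma)$ is dense in $\Lambda$.
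\item If $\gamma\cap K=\emptyset$, then $K=\Lambda\setminus O_\gamma$, $\Lambda=H(\gamma)$, and every periodic orbit in $\Lambda\setminus K$ is homoclinically related to $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Openness follows from transversality. The leaf of a singularity is invariant, so at a point of $\Lambda$ on this leaf we have $X\in E\cap F=\{0\}$. Thus this leaf misses $W^u(\gamma)$. A point $x$ with $\omega(x)=\Lambda$ lies in $O_\gamma$, and a point $y\in\cF^s(x)\cap W^u(\gamma)$ also has $\omega(y)=\Lambda$.

(2) If $x\in\Lambda\setminus K$, then $W^s(\Orb(x))$ meets $O_\gamma$, so $x\in O_\gamma$. Conversely, if $x\in O_\gamma$, the closure of $W^s(\Orb(x))$ in the basin is a saturated set containing $\gamma$. It therefore contains $W^s(\gamma)$, and so $\Lambda$. The saturation of an open subset of $W^u(\gamma)$ is open, hence meets $W^s(\gamma)$. So homoclinic points are dense in $W^u(\gamma)$, and $\Lambda=H(\gamma)$. Finally, if $\gamma'\cap K=\emptyset$, then $W^s(\gamma')$ meets $O_\gamma$ and $W^s(\gamma)$ meets $O_{\gamma'}$.
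\end{proof}

We use two known facts about entropy. First, $h_{top}(X|_\Lambda)>0$; see \cite{PYY21}. This does not require (A). Indeed, by \cite{CYZ}, for a $C^1$ diffeomorphism $f$ with a dominated splitting $E\oplus F$ on $\Lambda$ and Lebesgue almost every $x$ with $\omega(x)\subset\Lambda$, every limit $\mu$ of the empirical measures of $x$ satisfies $h_\mu(f)\ge\int\log|\det Df|_F|\,d\mu$. For $f=f_1$ the right side is positive. Second, under (A) the flow on $\Lambda$ is entropy expansive \cite{PYY21}. Then $\mu\mapsto h_\mu$ is upper semi-continuous, and the set of equilibrium states is non-empty and compact.

\subsection{The scaled metric and scaled Poincar\'e maps}
Let $\hd$ be the distance on $\Reg(X)$ obtained by dividing the Riemannian norm by $|X|$. Then
\[
\hd(x,x_t)\le|t|,\qquad d\le \|X\|\,\hd,\qquad \big|\log|X(x)|-\log|X(y)|\big|\le C\hd(x,y),
\]
and $f_t$ is $e^{C|t|}$-Lipschitz for $\hd$. For regular $x$ put $N(x)=X(x)^\perp$ and $\Psi_x(v)=\exp_x(|X(x)|v)$ for $v\in N(x)$. The scaled linear Poincar\'e flow $\psi_t^*:N(x)\to N(x_t)$ is $Df_t$, followed by orthogonal projection and by multiplication by $|X(x)|/|X(x_t)|$.

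We need Liao's estimates; see \cite[Section 2]{GY}, \cite[Section 2]{WW} or \cite[Section 2.3]{PYY}. They hold for any $C^1$ vector field, because in the charts $v\mapsto\exp_x(|X(x)|v)$ the field has unit length at the origin and a uniformly bounded, equicontinuous derivative. There are $\rho_0,C>0$ such that for all regular $x$ and all $t\in[1,2]$:
\begin{enumerate}
\item[(L1)] The map $(v,s)\mapsto f_s(\Psi_xv)$, for $|v|,|s|\le\rho_0$, is a $C$-bi-Lipschitz embedding for $\hd$. Its image contains the $\hd$-ball of radius $1/C$ about $x$.
\item[(L2)] There are $C^1$ maps $P_{t,x}$ and $\theta$ on $\{|v|\le\rho_0\}$ with $f_{t+\theta(v)}(\Psi_xv)=\Psi_{x_t}(P_{t,x}v)$ and $|\theta(v)|\le C|v|$. We have $P_{t,x}(0)=0$, and $DP_{t,x}(v)\to\psi_t^*$ as $v\to0$, uniformly in $x$ and $t$. The maps $\psi^*_t$ and their inverses are uniformly bounded.
\end{enumerate}

Over the regular points of $\Lambda$, let $E_N$ be the projection of $E$ to $N$ and let $F_N=F\cap N$. These bundles are $\psi^*$-invariant and uniformly transverse. We write $v=v^E+v^F$ and use the norm $\|v\|=\max\{|v^E|,|v^F|\}$. Multiplying $X$ and $\phi$ by the same large constant does not change equilibrium states. We may therefore assume that, for $t\geq1$,
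\begin{equation}\label{e.rates}
\|\psi_t^*|_{E_N(x)}\|\le\tfrac18\min\{1,\mm(\psi_t^*|_{F_N(x)})\},\qquad
\mm(\psi_t^*|_{F_N(x)})\ge16^t\,\frac{|X(x)|^2}{|X(x_t)|^2}.
\end{equation}
The first inequality is domination, together with $X\in F$. The second is area expansion for the plane spanned by $X(x)$ and a vector of $F_N(x)$.

Subdivide a regular orbit segment in $\Lambda$ at times $t_j$ with $t_{j+1}-t_j\in[1,2]$. Let $P_j=L_j+R_j$ be the corresponding maps from (L2), where $L_j=DP_j(0)$, and put $m_j=\mm(L_j|_{F_N})$. Fix $\rho\ll\rho_0$ so small that on $\{\|v\|\le\rho\}$ we always have
\begin{equation}\label{e.lip}
\Lip(R_j)\le\tfrac1{16}\min\{1,m_j\},
\end{equation}
with a factor $2$ to spare. By \eqref{e.rates},
\begin{equation}\label{e.prod}
\prod_{i=j}^{n-1}\frac{m_i}4\ \ge\ 4^{t_n-t_j}\frac{|X(x_{t_j})|^2}{|X(x_{t_n})|^2}.
\end{equation}
Let $\|v\|,\|v'\|\le\rho$, $\xi=v-v'$ and $\xi_+=P_jv-P_jv'$. Then \eqref{e.rates} and \eqref{e.lip} give
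\begin{equation}\label{e.cone}
\begin{aligned}
|\xi^E|\le|\xi^F|&\ \Longrightarrow\ |\xi_+^E|\le|\xi_+^F|\ \text{ and }\ \|\xi_+\|\ge\tfrac12m_j\|\xi\|,\\
|\xi_+^E|>|\xi_+^F|&\ \Longrightarrow\ |\xi^E|>|\xi^F|\ \text{ and }\ \|\xi_+\|\le\tfrac14\|\xi\|.
\end{aligned}
\end{equation}

\section{Good orbit segments}\label{s.good}

\begin{definition}
Let $c>0$. A segment $(x,t)$ in $\Lambda$ is \emph{$c$-good} if $2^s|X(x_{t-s})|^2\ge c$ for all $s\in[0,t]$. We also put
\[
r(x)=\inf_{s\ge0}2^s|X(x_{-s})|^2,\qquad \Lambda_c=\{x\in\Lambda:r(x)\ge c\}.
\]
\end{definition}

The set $\Lambda_c$ is a compact subset of $\Reg(X)$, and every segment that ends in it is $c$-good.

\subsection{The Bowen property}
\begin{lemma}\label{l.bowen}
There is $\vep_0>0$, and for each $c>0$ a constant $C_c$, with the following property. Let $(x,t)$ be $c$-good with $t\ge1$, and suppose that $\hd(x_s,y_s)\le\vep_0$ for $s\in[0,t]$. Then there is $\theta$ with $|\theta|\le1$ such that
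\[
\hd(x_s,y_{s+\theta})\le C_c\,2^{-\min\{s,t-s\}}\quad\text{for }s\in[0,t].
\]
Moreover $|\Phi(x,t)-\Phi(y,t)|\le C_c$.
\end{lemma}

\begin{proof}
Subdivide at $0=t_0<\dots<t_n=t$. We first show that any sequence with $v_{j+1}=P_jv_j$ and $\|v_j\|\le\vep\le\rho$ satisfies
\begin{equation}\label{e.decay}
\|v_j\|\le\frac{\|X\|^2}{c}\,\vep\,2^{-\min\{t_j,t-t_j\}}.
\end{equation}
If $|v_j^E|>|v_j^F|$, then \eqref{e.cone} gives $\|v_j\|\le4^{-j}\vep\le2^{-t_j}\vep$. Otherwise \eqref{e.cone} gives $\|v_j\|\le\vep\prod_{i=j}^{n-1}(2/m_i)$, and we apply \eqref{e.prod} and goodness.

For small $\vep_0$, (L1) gives $y_{t_j+\theta_j}=\Psi_{x_{t_j}}v_j$ with $\|v_j\|,|\theta_j|\le C\vep_0$. The injectivity in (L1), together with (L2), shows that $v_{j+1}=P_jv_j$ and $|\theta_{j+1}-\theta_j|\le C\|v_j\|$. Let $\theta=\theta_j$ for $t_j$ nearest to $t/2$. Summing \eqref{e.decay} gives the first assertion. The second follows from H\"older continuity.
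\end{proof}

\subsection{Shadowing and unstable disks}
The next lemma is a form of Liao's shadowing lemma; compare \cite{Liao,Gan}. We include the proof because we need the scaled metric and the control of time.

\begin{lemma}\label{l.shadow}
For each $c>0$ there is $T_c\geq1$ such that for each $\vep>0$ there is $\delta>0$ with the following property. Let $(x^1,\tau_1),\dots,(x^l,\tau_l)$ be $c$-good, with $\tau_i\ge T_c$ and $d(x^i_{\tau_i},x^{i+1})\le\delta$, where $x^{l+1}=x^1$. Then there are $z\in\Lambda$ and times $0=s_1<\dots<s_{l+1}$ with $z_{s_{l+1}}=z$ and
\[
|s_{i+1}-s_i-\tau_i|\le\vep,\qquad \hd(z_{s_i+s},x^i_s)\le\vep\quad\text{for }s\in[0,\tau_i].
\]
If $l=1$ and $\vep$ is small, then $z\in\Lambda_{c/2}$.
\end{lemma}

\begin{proof}
Subdivide each segment and repeat the list periodically. This gives maps $P_j$, $j\in\ZZ$. At the last step of the $i$-th segment, compose with the flow holonomy from the chart at $x^i_{\tau_i}$ to the chart at $x^{i+1}$. The endpoints lie in the compact set $\{|X|^2\ge c\}$. So, as $\delta\to0$, this holonomy takes time $o(1)$ and is $C^1$-close to a linear isometry of $\|\cdot\|$ that respects the splitting. We absorb the isometry into $L_j$. Then $m_j$ is unchanged and \eqref{e.lip} still holds. We have $R_j(0)=0$, except at these junction steps, where $R_j(0)=o(1)$.

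Define
\[
q_j=\inf_{i\le j}\ \prod_{h=i}^{j-1}\frac{m_h}4\ \leq 1,\qquad\text{so that}\qquad q_{j+1}=\min\{1,q_jm_j/4\}.
\]
By \eqref{e.prod}, the product over the last $s$ units of time of a segment is at least $2^sc/\|X\|^2$. Choose $T_c$ so that the product over a whole segment is at least $1$. Then $q_j\ge c/\|X\|^2$ at each junction, and all $q_j$ are positive. In the variables $u_j=v_j/q_j$, the equation $v_{j+1}=P_jv_j$ reads $u_{j+1}=\tilde L_ju_j+\tilde R_j(u_j)$. Since $4/m_j\le q_j/q_{j+1}\le4/\min\{1,m_j\}$, we have
\[
\|\tilde L_j|_{E_N}\|\le\tfrac12,\qquad\mm(\tilde L_j|_{F_N})\ge4,\qquad\Lip(\tilde R_j)\le\tfrac14,\qquad\sup_j\|\tilde R_j(0)\|=o(1).
\]
The solutions are the fixed points of the operator
\begin{equation}\label{e.op}
(\mathcal Tu)^E_{j+1}=\tilde L_ju_j^E+\tilde R_j^E(u_j),\qquad(\mathcal Tu)_j^F=\tilde L_j^{-1}\big(u_{j+1}^F-\tilde R_j^F(u_j)\big),
\end{equation}
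which is $\frac34$-Lipschitz in the supremum norm. Given a small $\vep_1$, for $\delta$ small it has a unique fixed point of norm at most $\vep_1$, and this fixed point is periodic. It defines a periodic orbit that stays near $\Lambda$, and hence lies in $\Lambda$. By \eqref{e.decay} and (L2), the time shifts accumulated along any one segment are $O(\vep_1)$, with a constant depending only on $c$. This gives the stated estimates when $\vep_1$ is small. The last assertion follows from periodicity and the Lipschitz continuity of $\log|X|$.
\end{proof}

\begin{lemma}\label{l.unst}
Let $y\in\Lambda$ with $r(y)>0$. On the ball $\{w\in F_N(y):|w|\le\rho\,r(y)/|X(y)|^2\}$ there is a $1$-Lipschitz map $w\mapsto v(w)\in N(y)$, with $v(0)=0$ and $v(w)^F=w$, such that $y'=\Psi_yv(w)$ lies in $\Lambda$. Moreover, for every $s\ge0$ there is $s'$ with
\[
|s'-s|\le C|w|\frac{|X(y)|^2}{r(y)},\qquad\hd(y_{-s},y'_{-s'})\le C|w|\,4^{-s}\frac{|X(y)|^2}{|X(y_{-s})|^2}.
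\]
\end{lemma}

\begin{proof}
Take $t_j=j$ for $j\le0$ and define $q_j$ as above. By \eqref{e.prod}, $q_0\ge r(y)/|X(y)|^2$. Use the operator \eqref{e.op} on sequences $(u_j)_{j\le0}$, with $(\mathcal Tu)_0^F=w/q_0$. It is a contraction of the ball of radius $\rho$, so we obtain an orbit $(v_j)_{j\le0}$ with $v_0^F=w$. Put $v(w)=v_0$.

The difference $\xi_j$ of two such orbits is bounded, so \eqref{e.cone} forces $|\xi_j^E|\le|\xi_j^F|$ for all $j$. This gives the Lipschitz bound. With \eqref{e.prod} it also gives
\[
\|v_{-j}\|\le|w|\,4^{-j}\frac{|X(y)|^2}{|X(y_{-j})|^2}\le |w|\,2^{-j}\frac{|X(y)|^2}{r(y)}.
\]
The estimates now follow from (L2). The backward orbit of $y'$ converges to $\Lambda$, so $y'\in\Lambda$.
\end{proof}

\begin{lemma}\label{l.related}
For each $c>0$ there is $\delta_c>0$ such that any two periodic points of $\Lambda_c$ at distance less than $\delta_c$ have homoclinically related orbits.
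\end{lemma}

\begin{proof}
Let $p,p'$ be such points. By Lemma~\ref{l.unst}, in the chart at $p$ the set $W^u(\Orb(p))$ contains a $1$-Lipschitz graph through $0$ over a ball of $F_N(p)$, whose radius depends only on $c$. If $\delta_c$ is small, $W^s(\Orb(p'))$ contains a graph of uniform size and small slope over $E_N(p)$ that passes close to $0$. The two graphs meet. The argument is symmetric in $p$ and $p'$.
\end{proof}

\begin{lemma}\label{l.typical}
Let $\mu$ be a regular ergodic measure on $\Lambda$. Then $\mu(\bigcup_c\Lambda_c)=1$, and every point of $\supp(\mu|_{\Lambda_c})$ is a limit of periodic points of $\Lambda_{c/2}$. In particular, $\Lambda$ contains a periodic orbit.
\end{lemma}

\begin{proof}
The function $\log|X(x_{-1})|-\log|X(x)|$ is bounded. By Birkhoff's theorem $\frac1n\log|X(x_{-n})|$ converges almost everywhere, and by recurrence the limit is $0$. Thus $r>0$ almost everywhere. For the second assertion, apply Lemma~\ref{l.shadow} to a segment that returns to $\Lambda_c$ near the given point. A regular ergodic measure exists because the entropy is positive.
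\end{proof}

\section{Proof of the main theorems}\label{s.main}

We state three results, whose proofs occupy the next three sections.

\begin{theorem}\label{t.unique}
Let $\mu,\nu$ be regular ergodic equilibrium states of $\phi$, and let $x^*\in\supp(\mu|_{\Lambda_c})$ and $y^*\in\supp(\nu|_{\Lambda_c})$. Suppose that a periodic orbit $\gamma$ is homoclinically related to the orbit of every periodic point of $\Lambda_{c/2}$ in some neighborhood of $\{x^*,y^*\}$. Then $\mu=\nu$ and $\supp\mu\supset H(\gamma)$.
\end{theorem}

\begin{theorem}\label{t.dense}
There is a periodic orbit in $\Lambda\setminus K$.
\end{theorem}

\begin{theorem}\label{t.two}
If \emph{(A)} holds and $\dim F=2$, then $K$ carries finitely many ergodic measures, each supported on a singularity or a periodic orbit.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{m.B} and \ref{m.A}]
Let $\gamma$ be given by Theorem~\ref{t.dense}. By Lemma~\ref{l.O}, $\Lambda=H(\gamma)$, and $K=\Lambda\setminus O_\gamma$ is compact, invariant, nowhere dense and contains the singularities. If $K=\Sing(X)\cap\Lambda$, then $\gamma$ satisfies (B). Conversely, a periodic orbit $\gamma'$ as in (B) is disjoint from $K$, so $K=\Lambda\setminus O_{\gamma'}=\Sing(X)\cap\Lambda$.

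Let $\mu,\nu$ be ergodic equilibrium states not supported in $K$. They give zero mass to $K$, so they are regular. By Lemma~\ref{l.typical} we can choose $c$, $x^*$ and $y^*$ as in Theorem~\ref{t.unique} with $x^*,y^*\notin K$. Periodic orbits passing near $x^*$ or $y^*$ lie outside $K$, so they are related to $\gamma$ by Lemma~\ref{l.O}. Hence $\mu=\nu$ and $\supp\mu=\Lambda$. This proves Theorem~\ref{m.B}. Theorem~\ref{m.A} is the case $K=\Sing(X)\cap\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{m.C}]
(1) Let $L$ be a Lipschitz constant of $X$, and fix $\beta\in(0,1)$ with $e^{2L\beta}\le2$. Since entropy is affine, (C) implies that all equilibrium states are regular. They form a compact set, so there is an open neighborhood $V$ of $\Sing(X)$ with $\mu(V)<\beta$ for all of them.

By the maximal ergodic inequality, each equilibrium state gives positive mass to the set of $x$ such that
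\[
\#\{0\le j\leq n:x_{-j}\in V\}\le\beta(n+1)\quad\text{for all }n\geq0.
\]
For such $x$ and any $n$ there is $j\le n$ with $x_{-j}\notin V$ and $n-j\le\beta(n+1)$. Hence $|X(x_{-n})|\ge e^{-L\beta(n+1)}\min_{\Lambda\setminus V}|X|$, so $x\in\Lambda_c$ for a constant $c$ independent of the measure.

Cover $\Lambda_c$ by finitely many open sets of diameter less than $\delta_{c/2}$. By Lemma~\ref{l.related} and Theorem~\ref{t.unique}, each of them meets $\supp(\mu|_{\Lambda_c})$ for at most one ergodic equilibrium state $\mu$.

(2) Combine Theorems~\ref{t.two} and \ref{m.B}. A measure of maximal entropy exists. Its ergodic components have positive entropy, so none of them is supported in $K$, and they all coincide.
\end{proof}

\section{Counting orbit segments}\label{s.count}

In this section we prove Theorem~\ref{t.unique}. Subtracting a constant from $\phi$, we assume $P(\phi)=0$. Let $\hd_n(x,y)=\max_{0\le s\le n}\hd(x_s,y_s)$. Fix $0<\vep\le\min\{\vep_0/2,1\}$. Given a Borel set $A\subset\Lambda_c$ and $n\geq1$, choose a maximal subset $\mathcal E_n(A)$ of $A\cap f_{-n}(A)$ whose points are at mutual $\hd_n$-distance greater than $\vep$. It is finite, because $\Lambda_c$ is compact in $\Reg(X)$. Put
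\[
Z_n(A)=\sum_{x\in\mathcal E_n(A)}e^{\Phi(x,n)}.
\]

\subsection{The lower bound}
\begin{proposition}\label{p.lower}
If $\mu$ is a regular ergodic equilibrium state and $\mu(A)>0$, then there is $b>0$ such that
\[
\widehat Z(s):=\sum_{n\ge1}Z_n(A)e^{-sn}\ge\frac bs\quad\text{for all small }s>0.
\]
\end{proposition}

\begin{proof}
By Birkhoff's theorem for $f_1$, there is $\alpha>0$ such that a positive measure set of points of $A$ visit $A$ with asymptotic frequency greater than $\alpha$. The Brin--Katok local entropy \cite{BK} of $f_1$ is invariant under the flow and has integral $h_\mu$, so it equals $h_\mu$ almost everywhere.

Fix $\eta>0$. There are then $\beta>0$ and a set $A'\subset A$ of positive measure such that, for all large $N$ and all $x\in A'$:
\begin{itemize}
\item $x_j\in A$ for at least $\alpha N$ integers $j\in[1,N-1]$;
\item $\Phi(x,N)\ge N(\int\phi\,d\mu-\eta)$;
\item the set $\{y:d(x_j,y_j)\le\beta\text{ for }j=0,\dots,N\}$ has measure at most $e^{-N(h_\mu-\eta)}$.
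\end{itemize}
By the mean ergodic theorem, $G_N=A'\cap f_{-N}(A')$ has measure at least $\mu(A')^2/2$ for infinitely many $N$. We consider only such $N$. Let $\mathcal E$ be a maximal subset of $G_N$ with mutual $\hd_N$-distances greater than $2\vep$.

The closed $\hd_N$-ball of radius $2\vep$ about a point $x\in\mathcal E$ can be divided into a number of pieces, bounded independently of $N$, within each of which orbits stay $\beta$-close for $d$ up to time $N$. To see this, sort the points $y$ of the ball by the approximate values of $y$, of $y_N$, and of the shift $\theta$ in Lemma~\ref{l.bowen}. The first two control a bounded initial and final period, and the lemma controls the period in between. It follows that $\#\mathcal E\ge e^{N(h_\mu-2\eta)}$ for large $N$. Since $h_\mu+\int\phi\,d\mu=0$,
\[
\sum_{x\in\mathcal E}e^{\Phi(x,N)}\ge e^{-3\eta N}.
\]

Let $0<s<\alpha$ and $k=\lfloor sN\rfloor$. For each $x\in\mathcal E$, choose $k$ of its visits to $A$ in $[1,N-1]$. There are at least $(\alpha N/k)^k\ge(\alpha/s)^k$ choices. Each choice cuts $(x,N)$ into segments of lengths $n_0,\dots,n_k$ with endpoints in $A$. Replace the $i$-th segment by a point $e^i\in\mathcal E_{n_i}(A)$ at $\hd_{n_i}$-distance at most $\vep$ from its initial point.

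The list $(n_i,e^i)_i$ determines the cuts. It also determines $x$, because $\mathcal E$ is $2\vep$-separated. By Lemma~\ref{l.bowen}, $\Phi(x,N)\le\sum_i\Phi(e^i,n_i)+(k+1)C_c$. Summing over all points and choices, we get
\[
(\alpha/s)^k\,e^{-3\eta N}\le e^{(k+1)C_c}\,e^{sN}\,\widehat Z(s)^{k+1}.
\]
Take $k$-th roots, let $N\to\infty$, and then let $\eta\to0$. This gives $\widehat Z(s)\ge\alpha e^{-C_c-1}/s$.
\end{proof}

\subsection{The choice of parameters}
Suppose that Theorem~\ref{t.unique} fails. There are two cases, which we treat together.

\emph{Case 1: $\mu\ne\nu$.} Choose a continuous function $g$ with $\int g\,d\mu=0$ and $\int g\,d\nu=1$. Take $\vep$ so small that $|g(x)-g(y)|\le\frac1{10}$ whenever $\hd(x,y)\le\vep$.

\emph{Case 2: $\mu=\nu$ and $H(\gamma)\not\subset\supp\mu$.} Choose an open set $V$ that meets $H(\gamma)$ and has positive distance from $\supp\mu$. Take $\vep$ so small that $\|X\|\vep$ is less than this distance.

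Let $\vep'=\vep/10$, and let $\delta$ be given by Lemma~\ref{l.shadow} for $c/4$ and $\vep'$. Choose Borel sets
\[
A\subset\Lambda_c\cap\supp\mu\cap B(x^*,\delta/3),\qquad B\subset\Lambda_c\cap\supp\nu\cap B(y^*,\delta/3)
\]
with $\mu(A)>0$ and $\nu(B)>0$. In Case 1 we shrink them so that, for some $N_0$ and all $\ell\ge N_0$,
\begin{equation}\label{e.birk}
\frac1\ell\int_{-\ell}^0g(x_s)\,ds\le\frac14\quad(x\in A),\qquad\frac1\ell\int_0^\ell g(y_s)\,ds\ge\frac34\quad(y\in B).
\end{equation}
In Case 2 put $N_0=1$.

By Lemma~\ref{l.typical} and the hypothesis, there are periodic points $p,p'\in\Lambda_{c/2}$ whose orbits are related to $\gamma$, within $\delta/3$ of $x^*$ and $y^*$ respectively. Take an orbit in $W^u(\Orb(p))\cap W^s(\Orb(p'))$. It lies in $\Lambda$ and its speed is bounded below. So a segment of it that ends close enough to $p'$, and late enough, is $c/4$-good. We thus get a $c/4$-good segment $(h,T_1)$, with $T_1\ge T_{c/4}$, that starts within $\delta/3$ of $p$ and ends within $\delta/3$ of $p'$. In Case 2 we may require it to pass through $V$, since such heteroclinic points are dense in $H(\gamma)$. In the same way we get a segment $(h',T_2)$ from near $p'$ to near $p$. Fix an integer $N_1\ge N_0+T_1+1$.

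\subsection{The upper bound}
\begin{proposition}\label{p.upper}
With these choices, there is $C$ such that for all $n$,
\[
\sum_{\substack{a+b=n\\ a,b\ge N_1}}Z_a(A)Z_b(B)\le C.
\]
\end{proposition}

\begin{proof}
It suffices to bound the part $S$ of the sum in which $a$ lies in a given residue class modulo $N_1$. Let $\mathcal W$ be the finite set of quadruples $(x,a,y,b)$, where $a,b$ are as in $S$, $x\in\mathcal E_a(A)$ and $y\in\mathcal E_b(B)$. For a word $\mathbf w=(x^i,a_i,y^i,b_i)_{i=1}^k\in\mathcal W^k$, apply Lemma~\ref{l.shadow} to
\[
(x^1,a_1),\ (h,T_1),\ (y^1,b_1),\ (h',T_2),\ (x^2,a_2),\ \dots,\ (y^k,b_k),\ (h',T_2).
\]
Let $z=z(\mathbf w)$ be the shadowing point, and let $\alpha_i$ and $\beta_i$ be the times at which it starts to follow $x^i$ and $y^i$. Then $\alpha_1=0$ and
\[
|\beta_i-\alpha_i-a_i-T_1|\le2\vep',\qquad|\alpha_{i+1}-\alpha_i-(n+T_1+T_2)|\le4\vep'.
\]
Sort the words by the sequence $(\lfloor\alpha_i/\vep'\rfloor)_{i\le k}$. There are at most $11^k$ classes. Put $t=k(n+T_1+T_2+1)$.

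\emph{Claim. If $\mathbf w,\bar{\mathbf w}$ are in the same class and $\hd_t(z,\bar z)\le\vep'$, then $\mathbf w=\bar{\mathbf w}$.}

Fix $i$, and note that $|\alpha_i-\bar\alpha_i|\le\vep'$. Suppose that $a_i<\bar a_i$, so that $\bar a_i-a_i\ge N_1$.

In Case 1, consider the time interval $[\beta_i,\bar\alpha_i+\bar a_i]$. Its length $\ell$ is within $1$ of $\bar a_i-a_i-T_1$, so $N_0\le\ell\le\min\{\bar a_i,b_i\}$. During this interval $z$ follows the beginning of $(y^i,b_i)$, while $\bar z$ follows the end of $(\bar x^i,\bar a_i)$. By \eqref{e.birk}, the averages of $g$ along $z$ and $\bar z$ are at least $0.65$ and at most $0.35$, respectively. But they differ by at most $0.1$, a contradiction.

In Case 2, $z$ follows the whole of $(h,T_1)$ while $\bar z$ follows a part of $(\bar x^i,\bar a_i)$, which lies in $\supp\mu$. So a point of $V$ is within $\hd$-distance $3\vep'$ of $\supp\mu$, again a contradiction.

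By symmetry $a_i=\bar a_i$, and then $|\beta_i-\bar\beta_i|\le5\vep'$. The flow has unit speed for $\hd$, so
\[
\hd_{a_i}(x^i,\bar x^i)\le4\vep'<\vep,\qquad\hd_{b_i}(y^i,\bar y^i)\le8\vep'<\vep.
\]
Hence $x^i=\bar x^i$ and $y^i=\bar y^i$, which proves the claim.

All the shadowing orbits lie in a compact subset of $\Reg(X)$ that depends on $n$ but not on $k$. So the points $z(\mathbf w)$ of one class form a $(t,\kappa)$-separated subset of $\Lambda$ for the original metric, with $\kappa>0$ independent of $k$. By Lemma~\ref{l.bowen},
\[
\Phi(z(\mathbf w),t)\ge\sum_{i=1}^k\big(\Phi(x^i,a_i)+\Phi(y^i,b_i)\big)-kC',
\]
where $C'$ is independent of both $n$ and $k$. Since $P(\phi)=0$, sums of $e^{\Phi(\cdot,t)}$ over $(t,\kappa)$-separated sets are at most $e^{o(t)}$. Therefore $S^k\le11^ke^{kC'}e^{o(k)}$ as $k\to\infty$, and $S\le11e^{C'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.unique}]
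Multiply the inequality of Proposition~\ref{p.upper} by $e^{-sn}$ and sum over $n$:
\[
\Big(\sum_{a\ge N_1}Z_a(A)e^{-sa}\Big)\Big(\sum_{b\ge N_1}Z_b(B)e^{-sb}\Big)\le\frac C{1-e^{-s}}.
\]
By Proposition~\ref{p.lower}, each factor on the left is at least a positive multiple of $1/s$ when $s$ is small. Letting $s\to0$ gives a contradiction.
\end{proof}

\section{Escaping from the singularities}\label{s.escape}

\begin{proposition}\label{p.escape}
There is $c_0>0$ such that, for every $T$, the set of $x\in\Lambda$ with $x_t\in\Lambda_{c_0}$ for some $t>T$ is dense in $\Lambda$.
\end{proposition}

\begin{proof}
Let $V$ be an open $\hd$-ball of radius at most $1$ centered at a regular point of $\Lambda$. For $x\in V\cap\Lambda$ and $t\ge0$ put
\[
\delta(x)=|X(x)|^2\,\hd(x,\partial V),\qquad R(x,t)=\min\{r(x_t),\,2^t\delta(x)\},\qquad m(V)=\sup_{x,t}R(x,t).
\]
The function $r$ is positive on the unstable manifold of a periodic orbit. By Lemmas~\ref{l.typical} and \ref{l.O}, such a manifold exists and is dense, so $m(V)>0$. It suffices to prove that $\inf_Vm(V)>0$. Indeed, let $c_0$ be half of this infimum. If $V$ is so small that $2^T\delta<c_0$ on $V$, then $R(x,t)\ge c_0$ forces $t>T$ and $x_t\in\Lambda_{c_0}$.

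Suppose that $m=m(V)\to0$ along a sequence of balls. We omit the index of the sequence. From the definitions,
\begin{equation}\label{e.R}
R(x,t+s)=\min\Big\{2^sR(x,t),\ \min_{0\le u\le s}2^{s-u}|X(x_{t+u})|^2\Big\}.
\end{equation}
Choose $(x,t)$ with $R(x,t)\ge m/2$, and advance $t$ by the least $s\geq 0$ for which $2^sR(x,t)=|X(x_{t+s})|^2$. After this change, the point $y=x_t$ satisfies
\[
R(x,t)=r(y)=|X(y)|^2\in[m/2,m].
\]
Passing to a subsequence, $y$ converges to a singularity $\sigma$, and $X(y)/|X(y)|$ converges to a unit vector $e\in F(\sigma)$. Let $J=DX(\sigma)$, and let $G$ be the sum of the generalized eigenspaces of $J$ whose eigenvalues have non-positive real part. Then $E(\sigma)\subset G$, and $\dim(G\cap F(\sigma))\le1$ by sectional expansion.

\emph{Step 1: a perturbation.} Fix a small $\rho'\in(0,\rho]$, independent of $V$. If $e\notin G$, let $w=0$. If $e\in G$, choose $w\in F_N(y)$ with $|w|=\rho'$. Let $y'=\Psi_yv(w)$ be given by Lemma~\ref{l.unst}. That lemma gives $\hd(y_{-s},y'_{-s})\le C\rho'$ for all $s\geq0$, so $r(y')\ge r(y)/2$. It also gives $t'$ with $|t'-t|\le1$ such that $x'=y'_{-t'}$ satisfies
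\[
\hd(x,x')\le C\rho'\,4^{-t}\frac{|X(y)|^2}{|X(x)|^2}\le C\rho'\,\hd(x,\partial V).
\]
Here we used $|X(y)|^2\le2^t\delta(x)$. So $x'\in V\cap\Lambda$ and $\delta(x')\ge\delta(x)/2$. As in \eqref{e.R}, for every $T\geq1$ we get
\begin{equation}\label{e.R2}
m\ge R(x',t'+T)\ge\min\Big\{2^{T-3}m,\ \min_{0\le u\le T}2^{T-u}|X(y'_u)|^2\Big\}.
\end{equation}

\emph{Step 2: the perturbed orbit accelerates.} Pass to a subsequence along which $w\to\bar w$ and $v(w)\to\bar v$. In a chart at $\sigma$ we have $y'=y+|X(y)|(\bar v+o(1))$, and so
\[
X(y')/|X(y)|\to e':=e+J\bar v.
\]
We claim that $e'\notin G$. This is clear if $e\notin G$, since then $\bar v=0$. If $e\in G$, then $G=E(\sigma)\oplus\RR e$. This space contains $\bar v-\bar w$, but it does not contain the non-zero vector $\bar w\in F(\sigma)\cap e^\perp$. So $\bar v\notin G$. As $J$ is invertible on $T_\sigma M/G$, the claim follows.

Hence there are $b>0$ and $\lambda\in(0,1)$ with $|e^{uJ}e'|^2\ge b\,2^{\lambda u}$ for all $u\ge0$. For fixed $T$, the vector $X(y'_u)/|X(y)|=Df_u(X(y'))/|X(y)|$ converges to $e^{uJ}e'$ uniformly for $u\in[0,T]$. Far enough along the sequence, \eqref{e.R2} therefore gives
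\[
m\ge\min\{1/8,\,b/4\}\,2^{\lambda T}m.
\]
For $T$ large this is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.dense}]
For each $T$, consider the set of $x\in\Lambda$ for which there is $t>T$ with $2^s|X(x_{t-s})|^2>c_0/2$ for all $s\in[0,t]$. It is open, and it is dense by Proposition~\ref{p.escape}. The points with $\omega(x)=\Lambda$ form a residual set. By Baire's theorem there are $x$ with $\omega(x)=\Lambda$ and times $t_n\to\infty$ such that every $(x,t_n)$ is $c_0/2$-good. We may assume that $x_{t_n}$ converges to some point $y$.

Apply Lemma~\ref{l.shadow} to the segments $(x_{t_n},t_{n'}-t_n)$ with $n'\gg n$. We obtain periodic points $p^n\in\Lambda_{c_0/4}$ that converge to $y$ and whose orbits converge to $\Lambda$ in the Hausdorff metric. By Lemma~\ref{l.related}, for large $n$ these orbits are all homoclinically related to one of them, say $\gamma$. They then lie in the closure of $W^s(\gamma)$, which consequently contains $\Lambda$.
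\end{proof}

\section{Two-dimensional center-unstable bundle}\label{s.two}

We now prove Theorem~\ref{t.two}. Take $\gamma$ from Theorem~\ref{t.dense} and put $O=O_\gamma$ and $W=W^u(\gamma)$, so that $K=\Lambda\setminus O$. Choose $\eta>0$ so small that $\Lambda\cap\{|X|\le2\eta\}$ misses $\gamma$ and lies in small disjoint Hartman--Grobman neighborhoods of the singularities. Put $\Lambda'=\Lambda\cap\{|X|\ge\eta\}$ and $\Sigma_y=\Psi_y(\{\|v\|<\rho\})$.

On a small forward invariant neighborhood of $\Lambda$, fix a cone field $\mathcal C$ around $F$ that is uniformly transverse to $\cF^s$. By domination and sectional expansion, we can choose it together with $T_0$ so that for $t\ge T_0$ the map $Df_t$ sends planes in $\mathcal C$ to planes in $\mathcal C$ and multiplies their area by at least $4$.

A \emph{$u$-curve} is a $C^1$ arc $\zeta$ along which $\zeta'$ and $X$ span a plane in $\mathcal C$. Its \emph{width} is $\int|\zeta'\wedge X|$. For $u$-curves in $\Sigma_y$ with $y\in\Lambda'$, width is uniformly comparable to length. Since $X\wedge X=0$, we have the following property:
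\begin{itemize}
\item[$(*)$] if $\tau\ge T_0$ is a $C^1$ function, then $s\mapsto f_{\tau(s)}(\zeta(s))$ is a $u$-curve of at least four times the width of $\zeta$.
\end{itemize}
For $y\in W\cap\Lambda'$, let $w(y)$ be the supremum of the widths of the $u$-curves in $O\cap\Sigma_y$ that contain $y$, possibly as an endpoint.

\begin{lemma}\label{l.width}
$\inf_{W\cap\Lambda'}w>0$.
\end{lemma}

\begin{proof}
Suppose not. The function $w$ is bounded below near $\gamma$, and backward orbits in $W$ converge to $\gamma$. So for large $n$ we can choose $y^n\in W\cap\Lambda'$ such that $w(y^n)<1/n$, while $w(y^n_{-t})\ge1/n$ whenever $t\ge1$ and $y^n_{-t}\in\Lambda'$. We may assume that $y^n\to y\in\Lambda'$.

\emph{Case 1: $|X(y_{-T})|>\eta$ for some $T>T_0+1$.} For large $n$ there is a $u$-curve of width $1/(2n)$ through $y^n_{-T}$ in $O\cap\Sigma_{y^n_{-T}}$. These curves shrink to a point, so the flow holonomy to $\Sigma_{y^n}$ is defined on them. By $(*)$ we get $w(y^n)\ge2/n$, a contradiction.

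\emph{Case 2: otherwise.} Then $y\in W^u(\sigma)$ for a singularity $\sigma$. Fix $t_0$ with $|X(y_{-t})|<\eta$ for all $t\ge t_0$. Let $t_n>t_0$ be the first time at which $z^n=y^n_{-t_n}$ has speed $\eta$. Then $t_n\to\infty$, and we may assume that $z^n$ converges to a regular point $z\in\Lambda\cap W^s_{loc}(\sigma)$.

We have $z\notin\cF^s(\sigma)$, because $X(z)\in F(z)$. As $\dim F=2$, it follows that $W^s(\sigma)$ is a hypersurface and $W^u(\sigma)$ is a curve. Near $z$, the hypersurface $W^s_{loc}(\sigma)$ coincides with the union of the local leaves $\cF^s_{loc}(z_s)$ for small $|s|$. So near $z$ it is either contained in $O$ or disjoint from $O$. Also $z^n\notin W^s_{loc}(\sigma)$ for large $n$, since its orbit reaches $y^n$ at time $t_n$.

We claim that there is a $u$-curve $\zeta_n\subset O\cap\Sigma_{z^n}$ through $z^n$, of width $1/(2n)$, that is disjoint from $W^s_{loc}(\sigma)$. If $z\notin O$, this follows from $w(z^n)\ge1/n$. If $z\in O$, then $O$ contains a neighborhood of $z$, and we take a segment that starts at $z^n$ in the direction $F_N(z^n)$ and points away from $W^s_{loc}(\sigma)$.

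The curves $\zeta_n$ shrink to $z$, and each lies on the same side of $W^s_{loc}(\sigma)$ as $z^n$. So all points of $\zeta_n$ pass near $\sigma$ and leave along the branch of $W^u(\sigma)$ that contains $y$. They cross $\Sigma_{y^n}$ near $y$, at times that depend in a $C^1$ way on the point and tend to infinity uniformly. The image of $z^n$ is $y^n$. By $(*)$ we again get $w(y^n)\ge2/n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.two}]
Let $x\in K$ with $|X(x)|\ge2\eta$. A neighborhood of $x$ is foliated by linearly ordered hypersurfaces, or \emph{plaques}, each made of the local strong stable leaves through a short orbit arc. A plaque that meets $K$ is disjoint from $O$.

Suppose that $K$ meets at least three plaques in every neighborhood of $x$. Since $W$ is dense in $\Lambda$, it has a point $y$ close to a point of $K$ on the middle plaque, and so between the two outer ones. The $u$-curves in $\Sigma_y$ are uniformly transverse to the plaques, and those contained in $O$ cannot meet the outer plaques. Thus $w(y)$ can be made arbitrarily small, contrary to Lemma~\ref{l.width}. By compactness, $K\cap\{|X|\ge2\eta\}$ is covered by finitely many plaques.

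A regular ergodic measure $\mu$ on $K$ gives positive mass to one of these plaques, say $Q$. The sets $f_t(Q)$ all have the same mass, and along a subsequence they converge to a subset of a compact orbit arc. This arc has positive mass, so $\mu$ is supported on a periodic orbit. Finally, a plaque meets at most one periodic orbit, and there are finitely many singularities.
\end{proof}

\section{Attractors with several measures of maximal entropy}\label{s.ex}

In this section we prove Theorem~\ref{m.D}. We modify the suspension of an expanding map of the two-torus by plugs, and then thicken it in a contracting direction.

\subsection{The plug}
Let $\beta:[0,1]\to[0,1]$ be smooth and zero near $0$ and $1$. Assume that it takes the value $\frac12$ at exactly two points $s_1<s_2$, with $\beta'(s_1)>0>\beta'(s_2)$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ near $0$ and to $0$ on $[\frac34,\infty)$. Fix $\kappa>4\beta'(s_1)$. On $\RR^2\times[0,1]$ consider the vector field
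\[
\dot w=\kappa\,\beta(s)\chi(|w|)\,w,\qquad\dot s=1-2\beta(s)\chi(|w|).
\]
It has a saddle at $(0,s_1)$, with eigenvalues $\kappa/2,\kappa/2,-2\beta'(s_1)$, and a source at $(0,s_2)$. It has no other zeros.

Off the axis, $|w|$ is non-decreasing and bounded along orbits, and $s+\frac2\kappa\log|w|$ increases at unit rate. So every forward orbit off the axis reaches the top. The unstable manifold of the saddle meets the top in a circle $|w|=\ell_0<1$. The open disk $|w|<\ell_0$ is the \emph{hole}, and its points come from the source.

The transition from bottom to top is a radial diffeomorphism $\Theta:\RR^2\setminus\{0\}\to\{|w|>\ell_0\}$, equal to the identity for $|w|\ge\frac34$. The transit time is
\begin{equation}\label{e.time}
1+\frac2\kappa\log\frac{|\Theta w|}{|w|}\ \ge1.
\end{equation}
The angular derivative of $\Theta$ is at least $1$. By Liouville's formula, its radial derivative is the exponential of the integral of the divergence in the $(|w|,s)$ half-plane. This divergence is positive near the saddle, and orbits from the bottom spend a uniformly bounded time away from the saddle. So the radial derivative is bounded below. Hence $\Theta^{-1}$ extends to a Lipschitz map of $\RR^2$ that collapses the closed hole to the \emph{entry point} $0$.

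Using an embedding of the unit disk, we can insert such a plug in a surface, with any prescribed smooth disk as its hole and with support in any neighborhood of the closed hole.

\subsection{Placing the plugs}
Let $q$ be a large odd integer. Put $\TT=\RR^2/\ZZ^2$ and $\tT=\RR^2/q\ZZ^2$, and let $\pi:\tT\to\TT$ be the covering map. Let $g:\TT\to\tT$ be the diffeomorphism $g(x,y)=(qx,-qy)$. We insert two kinds of plugs in $\tT\times[0,1]$.

\emph{First kind.} Choose disjoint closed disks $B_1,\dots,B_k\subset(0,\frac14)\times(-\frac14,\frac14)$ centered on the line $y=0$. Inside the interior of $B_i$, choose a closed square $Q_i$ centered on this line and the closure of a smooth open disk $D_i\subset\{y<0\}$, such that
\[
Q_i\cap D_i=Q_i\cap\{y<0\}.
\]
For large $q$ we can select two lifts $B_i+(m,0)\subset\tT$ whose preimages under $g$ lie in $Q_i$. We call these two lifts \emph{free}, and denote the union of their preimages by $\Delta_i$. In every other lift of $B_i$ we insert a plug whose hole is the lift of $D_i$.

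\emph{Second kind.} These plugs serve only to make a one-dimensional contracting direction sufficient. Consider the grid in $\tT$ formed by the lines $x=\frac14+\frac j2$ and $y=\frac14+\frac j2$, where $-q<j\le q$. We mark these lines as follows:
\begin{itemize}
\item if $0<j<q$, mark the closed segments of length $\frac14$ centered at the vertices;
\item if $-q<j<0$, mark the closed segments of length $\frac13$ centered at the midpoints of the edges;
\item if $j=0$ or $j=q$, leave the line \emph{bare}.
\end{itemize}
Parallel lines with indices $j$ and $-j$ project to the same circle in $\TT$, and for $0<j<q$ the projections of their marks cover that circle. The components of the marked set are segments and crosses. For each component, insert a plug whose hole is a thin neighborhood of it. We take the supports to be disjoint, close to the grid, and disjoint from the lifts of the $B_i$.

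All plugs are translates of members of a finite list that does not depend on $q$. Let $Y$ be the resulting vector field on $\tT\times[0,1]$, equal to $\partial_s$ outside the plugs, and let $\Theta$ now denote its transition map. Then $\Theta^{-1}$ extends to a map of $\tT$ whose Lipschitz constant $C_1$ is independent of $q$. Define
\[
S=\pi\circ\Theta\circ g:\ \TT\setminus\{\text{a finite set}\}\to\TT.
\]
For large $q$ we have $\mm(DS)\ge q/C_1\ge2$.

\begin{lemma}\label{l.trans}
For large $q$, the map $S$ has a dense forward orbit.
\end{lemma}

\begin{proof}
The entry points are uniformly separated. So a ball of radius $R\le3$ in $\tT$ contains a ball $B(w,c_1R)$ with no entry point, where $c_1>0$ is independent of $q$. By the Lipschitz bound, its image under $\Theta$ contains $B(\Theta w,c_1R/C_1)$. Take $q>2C_1/c_1$. Then the inner radius of an open set at least doubles under $S$, until we reach an iterate $V$ such that $g(V)$ contains a ball of radius $3$.

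It follows that $S(V)$ contains the set $\TT_0$ of points that lie under no plug. This set contains a neighborhood of $\{0,\frac12\}^2$ that is independent of $q$.

Since $q$ is odd, the four crossings of bare lines project to the four vertices of the grid in $\TT$. The squares of side $\frac12$ centered at these crossings meet no plug of the second kind, and their projections cover $\TT$. Their preimages under $g$ are within $O(1/q)$ of $\{0,\frac12\}^2$. The same holds after adding the lifts of the $B_i$ that meet these squares. Hence $S^2(V)\supset\TT\setminus\bigcup_i\overline{D_i}$.

Because $g$ reverses the sign of $y$, the preimage of $D_i$ in $\Delta_i$ lies in $Q_i\cap\{y>0\}$, which misses every $\overline{D_j}$. So $S^3(V)\supset\bigcup_iD_i$.

Thus the forward images of every open set have dense union. As $S$ is a local diffeomorphism off a finite set, Baire's theorem gives a point whose forward orbit is defined for all time and is dense.
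\end{proof}

\begin{lemma}\label{l.slow}
Let $\Delta=\bigcup_i\Delta_i$. There is $c_2>0$ such that, if $p\notin\Delta$ and $Sp,\dots,S^lp\in\Delta$, then the transit time of $g(p)$ is at least $c_2l$.
\end{lemma}

\begin{proof}
Since $S(\Delta_i)=B_i\supset\Delta_i$, the points $Sp,\dots,S^lp$ all lie in the same $\Delta_i$. There $S$ multiplies $y$ by $-q$. So $Sp$ is within $q^{-l}$ of $Q_i\cap\{y=0\}$, which is contained in $\partial D_i$. The point $g(p)$ lies in a lift of $B_i$, and this lift is not free because $p\notin\Delta$. Thus $\Theta g(p)$ is within $q^{-l}$ of a hole, and $g(p)$ is within $C_1q^{-l}$ of the corresponding entry point. Now apply \eqref{e.time}.
\end{proof}

\subsection{The attractor}
In each hole choose an open disk whose closure lies in the hole, and which contains the marked set if the hole is of the second kind. Let $\tT'$ be the complement of these disks, and define on $\tT$
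\[
\jmath(x,y)=\frac14\cos\frac{2\pi(y-\frac14)}q+\vep_1\cos\frac{2\pi(x-\frac14)}q .
\]
For small $\vep_1>0$, the function $\jmath$ takes different values at distinct points $w,w'\in\tT'$ with $\pi w=\pi w'$. Indeed, suppose that their $y$-coordinates differ. The first terms can agree only if $w$ and $w'$ lie on horizontal lines with indices $j$ and $-j$, where $0<|j|<q$. Then one of them would be marked, which is impossible. By compactness the first terms differ by a definite amount, and we choose $\vep_1$ accordingly. If the $y$-coordinates agree, the same argument applies to the second terms.

Let $\mathbb D$ be the closed unit ball of $\RR^{n-3}$ and let $e_1$ be a unit vector. For small $\vep_2>0$, the map
\[
G(w,z)=\big(g\pi(w),\ \jmath(w)e_1+\vep_2z\big)
\]
embeds $\tT'\times\mathbb D$ in $\tT\times\frac34\mathbb D$.

Remove from $\tT\times[0,1]$ a small open repelling ball about each source, and the backward $Y$-orbits of $(\tT\setminus\tT')\times\{1\}$. The remaining set $\mathcal B$ is compact and forward invariant, with top face $\tT'$. On $\mathcal B\times\mathbb D$ consider the vector field
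\[
X=Y-\kappa\beta(s)\,z\cdot\partial_z,
\]
and glue the top face into the bottom face by $G$. We obtain a compact space $\mathcal V$ with an injective semiflow $f_t$. Put $\Lambda=\bigcap_{t\geq0}f_t(\mathcal V)$.

The base point of a point of $\Lambda$ does not come from a source. So it lies in the closure $\mathcal B_0$ of the union of the $Y$-orbits that start at the bottom, and $\mathcal B$ is a neighborhood of $\mathcal B_0$ in $\tT\times[0,1]$. Its fiber coordinate satisfies $|z|\le\frac34$, because its past either crosses the gluing or converges to a saddle. Hence $\Lambda$ has a neighborhood in $\mathcal V$ that is a smooth $n$-manifold without boundary, and this neighborhood contains $f_t(\mathcal V)$ for large $t$. Take a compact neighborhood of $\Lambda$ with smooth boundary, embed it in its double, and extend $X$. This realizes $\Lambda$ as an attracting set in a closed $n$-manifold.

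The return map to the bottom covers $gSg^{-1}$. By Lemma~\ref{l.trans}, there is $w$ such that for every point $\xi$ over $(w,0)$ the set $\omega(\xi)$ meets every fiber over $\mathcal B_0$. In particular we may take $\xi\in\Lambda$. Given $\xi'\in\Lambda$ and $t>0$, the set $\omega(\xi)$ has a point in the fiber of $\xi'_{-t}$. The diameter of the image of this fiber under $f_t$ tends to zero as $t\to\infty$. So $\xi'\in\omega(\xi)$, and $\Lambda$ is an attractor.

\begin{lemma}\label{l.sh}
Let $a>0$ be a smooth function that does not depend on $z$ and equals $1$ near the saddles and near the gluing. Then $\Lambda$ is a sectional-hyperbolic attractor of $aX$, with $\dim F=3$ and hyperbolic singularities.
\end{lemma}

\begin{proof}
The bundle $E$ tangent to the fibers $\mathbb D$ is invariant. We compute the Lyapunov exponents of each ergodic measure on $E$ and on $TM/E$.

At a saddle they are $-\kappa/2$ on $E$, and $-2\beta'(s_1),\kappa/2,\kappa/2$ on $TM/E$. For a regular ergodic measure, typical orbits cross the gluing with positive frequency. So the exponents on $E$ are negative. On $TM/E$ the flow direction has exponent zero, and the other two exponents are positive because $\mm(DS)\ge2$.

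In every case the exponents on $E$ are negative and less than those on $TM/E$, and any two exponents on $TM/E$ have positive sum. A continuous subadditive cocycle over a compact set whose growth rate is negative for every ergodic measure tends to $-\infty$ at a uniform linear rate \cite{Sc}. We apply this to the tangent flow of $aX$, with the cocycles
\[
\log\|Df_t|_E\|,\qquad\log\frac{\|Df_t|_E\|}{\mm(Df_t|_{TM/E})},\qquad-\log\mm\big(\wedge^2Df_t|_{TM/E}\big).
\]
The first shows that $E$ is uniformly contracted. The second gives, by the usual graph transform, a continuous invariant complement $F\cong TM/E$ such that $E\oplus F$ is dominated. The third shows that $F$ is sectionally expanded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{m.D}]
Let $\mathcal Z$ be the part of $\mathcal V$ that lies over the free lifts. Its maximal invariant set is the disjoint union of horseshoes $\mathcal H_1,\dots,\mathcal H_k$. On each of them the flow of $X$ is the suspension of the full $2$-shift with roof $1$.

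Let $\mu$ be a regular ergodic measure of $X$ that is not supported on these horseshoes. A typical orbit leaves $\mathcal Z$ infinitely often. By Lemma~\ref{l.slow}, each stay of length $l$ in $\mathcal Z$ is immediately preceded by a time at least $c_2l$ spent outside $\mathcal Z$. Therefore
\[
\mu(\Lambda\setminus\mathcal Z)\ge\frac{c_2}{1+c_2}.
\]

Given $\vep\in(0,1)$, choose $a\ge1$ as in Lemma~\ref{l.sh}, equal to $1$ outside $\mathcal Z$, such that $\int_0^1ds/a=\vep$ over the free lifts of the squares $Q_i$. The ergodic measures of $aX$ are the normalizations of the measures $a^{-1}\mu$, where $\mu$ is ergodic for $X$. By Abramov's formula their entropy is $h_\mu(X)/\int a^{-1}d\mu$. For $\mu$ as above this is at most
\[
(1+1/c_2)\,h_{top}(X|_\Lambda),
\]
which does not depend on $\vep$. Point masses at singularities have zero entropy.

On the other hand, the flow of $aX$ on $\mathcal H_i$ is the suspension of the full $2$-shift with roof $\vep$. It has a unique measure of maximal entropy, with entropy $(\log2)/\vep$. For small $\vep$, these $k$ measures are exactly the ergodic measures of maximal entropy of $aX$ on $\Lambda$.
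\end{proof}

\end{document}
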